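\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\normalfont(\alph*)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
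\DeclareMathOperator{\Sp}{Sp}

\title[Exceptional collections and cyclic quotient degenerations]{Exceptional collections and cyclic quotient degenerations of rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $(Y,H)$ be a polarized rational surface. We prove that, up to deformation and twist, every exceptional collection of stable bundles whose slopes are nondecreasing and span less than $-K_Y\cdot H$ comes from exactly one degeneration with a chain of cyclic quotient singularities. Collections of constant slope classify surfaces with one cyclic quotient singularity together with a smoothing component. Among these, orthogonal collections classify singularities of class $T$. There is no restriction on the Picard number.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $W$ be a projective surface with $p_g=q=0$ and a cyclic quotient singularity, and let $Y$ be a smoothing of $W$. Under mild assumptions, the singularity leaves an exceptional collection on $Y$. A $\Q$-Gorenstein smoothing of the Wahl singularity $\frac1{n^2}(1,na-1)$ gives one bundle of rank $n$ (Hacking \cite{Ha}). For $\frac1{dn^2}(1,dna-1)$ it gives $d$ orthogonal bundles of rank $n$ (Cho \cite{Cho}; see also Kawamata \cite{Kaw}).

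An arbitrary cyclic quotient singularity can have many smoothing components. They correspond to its \emph{M-resolutions} $Z\to W$, the partial resolutions with Wahl singularities and relatively nef canonical class \cite{KSB,BC}. The singular points of $Z$ lie on a chain of rational curves, and their bundles form an exceptional collection (Tevelev--Urz\'ua \cite{TU}). All these constructions go from surfaces to bundles. We study the opposite direction.
\begin{quote}
Which exceptional collections come from degenerations? Does the collection determine the singular surface and the smoothing component?
\end{quote}
We answer both questions in the range where the canonical class is negative.

\begin{theorem}[see Theorem~\ref{thm:main} for details]\label{thm:intro}
Hacking's construction gives a bijection between the following sets.
\begin{enumerate}
\item Equisingular deformation classes of rational surfaces $W$ with cyclic quotient singularities lying along an oriented chain $\Gamma$ of rational curves, equipped with a smoothing component at each singular point and an ample class $H$ such that $(K_W+\Gamma)\cdot H<0$.
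\item Deformation classes, modulo twist, of smooth polarized rational surfaces $(Y,H)$ with an exceptional collection $E_0,\dots,E_s$ of slope stable bundles such that
\begin{equation}\label{eq:window}
\mu_H(E_0)\le\dots\le\mu_H(E_s)<\mu_H(E_0)-K_Y\cdot H .
\end{equation}
\end{enumerate}
\end{theorem}

Each maximal run of bundles of equal slope corresponds to one point of $W$. Thus collections of constant slope classify surfaces with a single cyclic quotient singularity and a chosen smoothing component, $\Q$-Gorenstein or not. The component is $\Q$-Gorenstein exactly when the collection is orthogonal, which gives a converse to Cho's theorem (Corollary~\ref{cor:one}).

Cho's motivation was the parallel between three block collections \cite{KN} and toric del Pezzo surfaces of Picard number one with singularities of class $T$ \cite{HP}. Corollary~\ref{cor:toric} matches blocks with singular points for any number of blocks and any value of $K_Y^2$.

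For single bundles on $\PP^2$ the bijection is Hacking's \cite{Ha}. It comes from comparing two classifications by Markov triples. Perling \cite{Pe} attached a toric surface with Wahl singularities to each numerically exceptional sequence of maximal length with nonzero ranks, without asserting that it is a degeneration. For del Pezzo surfaces, Urz\'ua and Z\'u\~niga \cite{UZ} deduce from the work of Hacking and Perling that exceptional bundles and full exceptional collections of bundles come from degenerations. They also classify the Wahl singularities that occur. Theorem~\ref{thm:intro} treats all rational surfaces, keeps track of the polarization, and adds uniqueness. It says nothing when $K\cdot H\ge0$, and the analogous statement fails on Enriques surfaces (Remark~\ref{rem:enriques}).

The proof has two main steps. In \S\ref{sec:bundles} we complete a collection to a full one while preserving \eqref{eq:window}. The theorems of Kuleshov--Orlov \cite{KO} and Kuleshov \cite{Ku} of this kind use stability with respect to $-K_Y$, which is not available here. We move the polarization instead, with an estimate independent of the ranks. In \S\ref{sec:chains} we show that a rational surface with a chain of curves as above is determined up to deformation by lattice data. This reduces to the Torelli theorem of Gross--Hacking--Keel \cite{GHK}.

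\subsection*{Notations and conventions}
\begin{itemize}
\item Surfaces are complex and projective. Polarizations are ample $\Q$-divisor classes. Stability means slope stability. We write $K$ for the canonical class when the surface is clear.
\item For a sheaf $E$ of positive rank, $\mu(E)=c_1(E)/\rk E$ is a $\Q$-divisor class, $\mu_H(E)=\mu(E)\cdot H$, and $\Delta(E)=\frac12\mu(E)^2-\ch_2(E)/\rk E$.
\item A sheaf $T$ is \emph{rigid} if $\Ext^1(T,T)=0$. A bundle $T$ is \emph{tilting} if $\Ext^{>0}(T,T)=0$ and $T$ generates the bounded derived category as a thick subcategory. In an exceptional collection, $\Ext^*(E_j,E_i)=0$ for $j>i$.
\item A \emph{chain} $C=C_1+\dots+C_r$ on a smooth surface consists of smooth rational curves with $C_j\cdot C_{j+1}=1$ and no other intersections. It may be empty. The numbering is part of the data.
\end{itemize}

\section{Exceptional collections of stable bundles}\label{sec:bundles}

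Let $Y$ be a smooth rational surface, and put $N=\rk K_0(Y)$. Let $E,F$ have positive ranks $r,r'$, and put $\xi=\mu(F)-\mu(E)$. Riemann--Roch gives
\begin{gather}
\chi(E,F)=rr'\bigl(1+\tfrac12\xi\cdot(\xi-K)-\Delta(E)-\Delta(F)\bigr),\label{eq:RR}\\
\chi(E,F)-\chi(F,E)=-rr'\,K\cdot\xi.\label{eq:skew}
\end{gather}
An exceptional bundle has $\Delta=\frac12(1-r^{-2})$. So if $E$ and $F$ are exceptional, then
\begin{equation}\label{eq:pair}
\chi(F,E)=0\iff \xi\cdot(\xi+K)=-r^{-2}-r'^{-2}.
\end{equation}

Call $H\in\Pic(Y)_\R$ \emph{admissible} if it is nef, $H^2>0$ and $K\cdot H<0$. Admissible classes exist, by pullback from a minimal model, and they form a convex set with nonempty interior. An admissible class is \emph{generic} if it is ample and is orthogonal to no nonzero rational class.

For a nonzero bundle $T$, let $\mu^+_H(T)$ be the supremum of $\mu_H$ over its nonzero subsheaves. Put $\mu_H^-(T)=-\mu_H^+(T^\vee)$ and
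\[
\sigma_H(T)=-K\cdot H-\mu_H^+(T)+\mu_H^-(T).
\]
We call $T$ \emph{$H$-narrow} if $\sigma_H(T)>0$. Then $\Hom(T,T\otimes L)=0$ for every line bundle $L$ with $L\cdot H\le K\cdot H$. In particular $\Ext^2(T,T)=0$. The goal of this section is the following statement.

\begin{proposition}\label{prop:complete}
If $H$ is admissible, every $H$-narrow rigid bundle is a direct summand of an $H$-narrow tilting bundle.
\end{proposition}

The first lemma is an application of Mukai's lemma, as in \cite{KO,Ku,Kar}.

\begin{lemma}\label{lem:HN}
Let $H$ be generic and let $T$ be an $H$-narrow rigid bundle. The Harder--Narasimhan factors of $T$, in order of increasing slope, are $E_1^{\oplus m_1},\dots,E_k^{\oplus m_k}$, where $E_1,\dots,E_k$ is an exceptional collection of stable bundles.
\end{lemma}

\begin{proof}
Consider an exact sequence $0\to G'\to G\to G''\to0$. Suppose that $G$ is rigid, that $\Hom(G',G'')=0$, and that all $\Ext^2$ groups among $G',G''$ vanish. Then $\Ext^1(G,G)$ surjects onto $\Ext^1(G',G)$, $\Ext^1(G,G'')$ and $\Ext^1(G',G'')$. The first two groups contain $\Ext^1(G',G')$ and $\Ext^1(G'',G'')$. Hence $G'$ and $G''$ are rigid, and $\Ext^*(G',G'')=0$.

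By narrowness, all $\Ext^2$ groups among the Harder--Narasimhan factors vanish. So every subquotient $G$ of the filtration is rigid. Moreover, $\Ext^1(G,G)$ surjects onto the $\Ext^1$ from its factor of largest slope to its factor of smallest slope. The factors are therefore rigid and semiorthogonal.

Let $G$ be one factor. Since $\chi(G,G)>0$, we have $\Delta(G)<\frac12$. As $H$ is generic, all Jordan--H\"older factors of $G$ have the class $\mu(G)$, and $\Delta(G)$ is a weighted average of their discriminants. So the double dual $E$ of one of them has $\Delta(E)<\frac12$. It is stable, $\Ext^2(E,E)=0$ and $\chi(E,E)>0$. Hence $E$ is exceptional.

Choose $E^{\oplus m}\subset G$ with torsion-free quotient $G''$ and $m$ maximal. A nonzero map $E\to G''$ would be injective with torsion-free cokernel, because $E$ is stable and locally free. Since $E$ is rigid, this would contradict maximality. So $\Hom(E,G'')=0$, and $G''$ is rigid by the first paragraph. If $G''\ne0$, then $\Delta(G'')<\frac12$ and \eqref{eq:RR} gives $\chi(E,G'')>0$. This is impossible because $\Hom$ and $\Ext^2$ vanish.
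\end{proof}

We call the $E_i$ the \emph{$H$-factors} of $T$. The $H$-factors of a direct summand of $T$ are among those of $T$. The next lemma combines Bongartz's completion \cite{Bo} with the universal extensions used in \cite{HiP}.

\begin{lemma}\label{lem:Bongartz}\leavevmode
\begin{enumerate}
\item If $P,T$ are rigid and $\Ext^1(P,T)=0$, there is an extension $0\to P\to T'\to T^{\oplus m}\to0$ such that $T\oplus T'$ is rigid.
\item Let $E_1,\dots,E_k$ be an exceptional collection of bundles. Let $T$ be a rigid iterated extension of the $E_i$, possibly zero. Then $T$ is a direct summand of a rigid iterated extension of the $E_i$ which generates all the $E_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the universal extension, so that $\Ext^1(T,T')=0$. The sequence also gives $\Ext^1(P,T')=\Ext^1(T',T)=0$, and then $\Ext^1(T',T')=0$.

(b) Start with $M=E_i$. For $j=i+1,\dots,k$ in turn, replace $M$ by the universal extension of $M$ by $E_j\otimes\Ext^1(M,E_j)^*$. The result $P_i$ has $\Ext^1(P_i,E_j)=0$ for all $j$. The sum $P=\bigoplus P_i$ is rigid and generates all the $E_i$. Now apply (a).
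\end{proof}

Fix a norm on $\Pic(Y)_\R$ and a compact convex polytope $\Sigma$ of admissible classes with nonempty interior. Generic classes are dense in $\Sigma$.

\begin{lemma}\label{lem:Lipschitz}\leavevmode
\begin{enumerate}
\item Fix a rigid bundle $T$. As $H$ runs over the generic classes in $\Sigma$ for which $T$ is narrow, the classes $\mu$ of the $H$-factors of $T$ form a finite set.
\item There is $\lambda>0$ such that, for every rigid bundle $T$, the function $H\mapsto\max(\sigma_H(T),0)$ is $\lambda$-Lipschitz on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be the difference of the classes $\mu$ of two $H$-factors, taken so that $\xi\cdot H\ge0$. Then $\xi\cdot H\le-K\cdot H$, and $\xi\cdot(\xi+K)\ge-2$ by \eqref{eq:pair}. The intersection form is negative definite on $H^\perp$, uniformly for $H\in\Sigma$. So $\|\xi\|$ is bounded by a constant depending only on $\Sigma$. The classes $\mu$ of the factors have weighted average $\mu(T)$ and denominators at most $\rk T$. This proves (a).

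The function $\sigma_H(T)$ is a finite-valued infimum of linear functions on a polytope, so it is continuous. Let $H$ be generic with $\sigma_H(T)>0$, and take $\xi$ for the two extreme factors. One of them is a subsheaf of $T$ and the other is a quotient. So for all $H'\in\Sigma$,
\[
\sigma_{H'}(T)\le-(K+\xi)\cdot H'\le\sigma_H(T)+\lambda\|H'-H\|,
\]
where $\lambda$ depends only on $\Sigma$. By continuity, $\sigma_{H'}(T)\le\sigma_H(T)+\lambda\|H'-H\|$ for all $H$ in the closure of the set where $T$ is narrow. This proves (b).
\end{proof}

Let $H$ be generic and put $w=-K\cdot H$. For a narrow rigid bundle $T$, let $\Sp_H(T)$ be the set of bundles $E(jK)$, where $j\in\Z$ and $E$ is an $H$-factor of $T$. If $E_1,\dots,E_k$ is exceptional, then so is $E_2,\dots,E_k,E_1(-K)$, and this rotation preserves fullness. So the members of $\Sp_H(T)$ with slopes in any half-open interval of length $w$ form an exceptional collection. It has at most $N$ members, and it is full if $T$ is tilting.

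\begin{lemma}\label{lem:gap}
Let $T$ be an $H$-narrow rigid bundle, where $H\in\Sigma$.
\begin{enumerate}
\item If $H$ is generic, there is a rigid bundle $T_1$ with $\Sp_H(T_1)=\Sp_H(T)$ and $\sigma_H(T_1)\ge w/N$.
\item If $H$ is generic and $\Sp_H(T)\subset\Sp_H(U)$ for an $H$-narrow tilting bundle $U$, then $T$ is a summand of a tilting bundle $U'$ with $\sigma_H(U')\ge\sigma_H(T)/N$.
\item If $T$ is a summand of an $H$-narrow tilting bundle, then it is a summand of one with $\sigma_H\ge\sigma_H(T)/2N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The slopes of $\Sp_H(T)$ leave a gap $(x,y)$ of length at least $w/N$. Apply Lemma~\ref{lem:Bongartz}(b) to the zero sheaf and the members with slopes in $[y-w,x]$.

(b) The interval $[\mu_H^+(T),\mu_H^-(T)+w]$ has length $\sigma_H(T)$. The slopes of $\Sp_H(U)$ cut it into at most $N$ pieces. Let $(x,y)$ be the longest. The members of $\Sp_H(U)$ with slopes in $[y-w,x]$ form a full exceptional collection containing the $H$-factors of $T$. Apply Lemma~\ref{lem:Bongartz}(b).

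(c) Apply (b) at a generic class sufficiently close to $H$, and use Lemma~\ref{lem:Lipschitz}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Denote the assertion by $\mathsf P(Y,H)$.

\emph{Step 1: $\mathsf P(Y,H)$ does not depend on $H$.} Any two admissible classes lie in a polytope $\Sigma$ as above. Assume $\mathsf P(Y,H')$ for some $H'\in\Sigma$. Let $H\in\Sigma$, put $\delta=\lambda\|H-H'\|$, and let $T$ be a rigid bundle with
\begin{equation}\label{eq:close}
\sigma_H(T)>3N\delta .
\end{equation}
Then $\sigma_{H'}(T)\ge\sigma_H(T)-\delta>0$. By Lemma~\ref{lem:gap}(c), $T$ is a summand of a tilting bundle $U$ with $\sigma_{H'}(U)\ge(\sigma_H(T)-\delta)/2N>\delta$. So $U$ is $H$-narrow.

Now let $H$ be generic with $3N^2\delta<\min_{H''\in\Sigma}(-K\cdot H'')$, and let $T$ be any $H$-narrow rigid bundle. The bundle $T_1$ of Lemma~\ref{lem:gap}(a) satisfies \eqref{eq:close}, so it is a summand of an $H$-narrow tilting bundle. By Lemma~\ref{lem:gap}(b), so is $T$. Thus $\mathsf P$ spreads to all generic classes within a fixed distance of $H'$. After finitely many steps it holds for all generic classes in $\Sigma$. Finally, for arbitrary $H\in\Sigma$ and $H$-narrow $T$, some generic $H'$ satisfies \eqref{eq:close}.

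\emph{Step 2: invariance under blowing up.} Let $\pi\colon\hat Y\to Y$ be the blow-up of a point, with exceptional curve $e$. Let $H$ be admissible on $Y$. On $\hat Y$ we use the class $\pi^*H$, for which $\mu^\pm$ depend only on the restriction of a bundle to $\hat Y\setminus e$.

Let $T$ be a narrow rigid bundle on $\hat Y$. Then
\[
\Ext^2(T,T(-e))=\Hom(T,T(K+e))^*=0,
\]
so $T|_e$ is rigid. After twisting by a multiple of $e$, we have $T|_e=\OO_e^{\oplus a}\oplus\OO_e(-1)^{\oplus b}$. The kernel of $T\to\OO_e(-1)^{\oplus b}$ is trivial on $e$. Hence
\[
0\to\pi^*G\to T\to\OO_e(-1)^{\oplus b}\to0,
\]
where $G=R\pi_*T$ is a narrow bundle. Since $\Ext^2(\OO_e(-1),T)=\Hom(T,\OO_e(-2))^*=0$, the group $\Ext^1(G,G)=\Ext^1(\pi^*G,T)$ is a quotient of $\Ext^1(T,T)$. So $G$ is rigid.

Assume $\mathsf P(Y,H)$, and let $U$ be a narrow tilting bundle with summand $G$. Form the universal extension $0\to\pi^*U^{\oplus m}\to P_e\to\OO_e(-1)\to0$. Near $e$, the sheaf $P_e$ is the sum of $\OO(e)$ and a trivial bundle. The bundle $P=\pi^*U\oplus P_e$ generates the derived category, and
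\[
\Ext^1(P,\pi^*U)=\Ext^1(P,\OO_e(-1))=0.
\]
Hence $P$ is rigid and $\Ext^1(P,T)=0$. Lemma~\ref{lem:Bongartz}(a) gives a rigid generator $T\oplus T'$. Away from $e$ it is an iterated extension of summands of $\pi^*U$. So it is narrow, and therefore tilting.

Conversely, assume $\mathsf P(\hat Y,\pi^*H)$, and let $G_0$ be narrow and rigid on $Y$. Complete $\pi^*G_0$ to a narrow tilting bundle $T$. Since $T|_e$ has a trivial summand, the twist above is by $\OO$ or $\OO(e)$. In both cases $G_0$ is a summand of the resulting bundle $G$. This bundle generates because $R\pi_*$ is essentially surjective.

\emph{Step 3: the plane.} By Steps 1 and 2 we may assume $Y=\PP^2$. The $H$-factors of $T$ belong to a full exceptional collection of stable bundles \cite{KO}. For any ordered pair in this collection, \eqref{eq:pair} gives $0<\deg\xi<3$. So Lemma~\ref{lem:Bongartz}(b) produces a narrow tilting bundle.
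\end{proof}

\section{Chains of rational curves and their deformations}\label{sec:chains}

In this section $X$ is a smooth rational surface and $C\subset X$ is a chain. An \emph{anticanonical cycle} is a connected singular nodal member of $|-K|$. Call a $(-1)$-curve \emph{removable} if it is a component of $C$ or has intersection number at most $1$ with $C$. Contracting it takes $C$ to a chain. The divisor $K+C$ is the pullback of its image plus an effective exceptional divisor. So if $K+C$ is not pseudoeffective, neither is its image.

The next lemma uses termination of adjunction, as in \cite{MM}.

\begin{lemma}\label{lem:minimal}
Suppose that $K+C$ is not pseudoeffective and that there is no removable curve. Then either
\begin{enumerate}[label=\normalfont(\roman*)]
\item $C$ is contained in an anticanonical cycle, or
\item $X$ is a Hirzebruch surface with a ruling whose fiber $f$ satisfies $C\cdot f\le1$.
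\end{enumerate}
\end{lemma}

\begin{proof}
The case $C=0$ is clear, so assume $C\ne0$. Then $C\cdot(K+C)=-2$.

First let $\rho(X)\le2$. On $\PP^2$ we have $\deg C\le2$, and a general member of $|-K-C|$ gives (i). On $\FF_k$ write $C\sim aS+bf$ with $S^2=-k$. We may assume $a\ge2$. Then $p_a(C)=0$ gives $2b=2+ka$, and the hypothesis gives $b\le k+1$. If $k=0$, the other ruling gives (ii). Otherwise $a=2$ and $-K-C\sim f$, and a general fiber gives (i).

Now let $\rho(X)\ge3$. We will use the following fact: if $B$ is a smooth rational curve with $B^2\ge0$, then $|B|$ has a non-integral member. Indeed, $|B|$ is free of dimension $B^2+1$. For $B^2=0$ or $1$ it defines a ruling or a birational morphism to $\PP^2$, and the fact follows from $\rho(X)\ge3$. For $B^2\ge2$ it has a singular member, which is not integral because its arithmetic genus is $0$.

We claim that there is no irreducible curve $B$ with
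\begin{equation}\label{eq:good}
K\cdot B<0,\qquad|K+C+B|=\emptyset .
\end{equation}
Take one of minimal degree for an ample class. For an effective divisor $M\ne0$ we have $h^0(K+M)=h^1(\OO_M)$. So $B$ is smooth and rational, and either $B\subset C$ or $B\cdot C\le1$. As $B$ is not removable, $B^2\ge0$. A non-integral member of $|B|$ then has a component of smaller degree satisfying \eqref{eq:good}. This proves the claim.

Put $t=(K+C)^2$, so that $K\cdot(K+C)=t+2$. Suppose $t\le-2$. Choose a $(-1)$-curve $e$ and a divisor $M\in|e+m(K+C)|$ with $m\ge0$ maximal. Then $K\cdot M<0$, so some component of $M$ satisfies \eqref{eq:good}. Hence $t\ge-1$.

Now $\chi(-K-C)=t+2>0$ and $h^0(2K+C)=0$. So there is $M\in|-K-C|$, and $K\cdot M<0$. Every such $M$ is integral, since otherwise a component would satisfy \eqref{eq:good}. By adjunction $M$ is smooth and rational, and by the fact above $M^2=-1$. It is not a component of $C$. Any other $(-1)$-curve would be removable, because $C+M\sim-K$.

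Take a singular fiber $F$ of a ruling of $X$. Its only $(-1)$-curve is $M$, so it has at least three components. A component outside $C+M$ would have nonnegative canonical degree, and so would be disjoint from $C+M$. Since $F$ is connected, it is supported on $C+M$. As $-K\cdot F=2$, the chain $C$ also has a horizontal component, so it has at least three components. By adjunction $M$ meets the two end curves of $C$ once each, and no other component. Thus $C+M$ is a cycle.
\end{proof}

Let $\hat C$ be an oriented anticanonical cycle, and let $\hat C^\perp\subset\Pic X$ be the lattice orthogonal to its components. The \emph{period point} is the restriction map $\hat C^\perp\to\Pic^0\hat C=\C^*$. We use two results from \cite[Theorem~1.8, Lemma~1.3 and Proposition~2.9]{GHK}.
\begin{itemize}
\item Every homomorphism $\hat C^\perp\to\C^*$ is the period point of a deformation of $(X,\hat C)$.
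\item An isometry between the Picard lattices of two such pairs is induced by an isomorphism if it preserves the classes of the boundary components, the positive cone, the set of effective classes $e$ with $e^2=K\cdot e=-1$, the set of classes of $(-2)$-curves disjoint from the boundary, and the period point.
\end{itemize}
If the period point is injective, no curve is disjoint from $\hat C$.

Let $\MM$ be the stack of pairs $(X,C)$ with $H^2(T_X(-\log C))=0$, together with an isometry between $\Pic X$ and a fixed lattice. It is smooth, so its connected components are irreducible. We say that a class $H$ is \emph{ample off $C$} if it is nef, $H^2>0$, and $H$ is positive on every irreducible curve not contained in $C$. In that case $H-\Theta$ is ample for some effective $\Q$-divisor $\Theta$ supported on the $H$-trivial curves. So this is an open condition in families.

\begin{proposition}\label{prop:Torelli}
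Let $H$ be a nef $\Q$-divisor class on $X$ with $H^2>0$ and $(K+C)\cdot H<0$.
\begin{enumerate}
\item $H^2(T_X(-\log C))=0$.
\item Let $(X',C',H')$ be another such triple. Identify $\Pic X$ with $\Pic X'$ by an isometry preserving $K$, $H$ and each $C_j$. Then the two marked pairs lie in the same component of $\MM$.
\item The members of this component on which $H$ is ample off $C$ form a connected open substack. It is nonempty if $H+\varepsilon(K+\sum\delta_jC_j)$ is nef on $X$ for some $\varepsilon>0$ and some $0\le\delta_j<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Contract removable curves until Lemma~\ref{lem:minimal} applies. The dual space $H^0(\Omega^1_X(\log C)(K))$ injects into the corresponding space of each contraction. In case (i) it is contained in $H^0(\Omega^1_X)=0$. In case (ii) the bundle restricts to a general fiber as an extension of line bundles of negative degree, so it has no sections.

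\emph{Specialization to a cycle.} We show that the component of $(X,C)$ contains a pair whose chain lies in an anticanonical cycle $\hat C$. Consider first the fully contracted pair. In case (ii), $C$ is empty, a fiber, or a section together with at most two fibers. Scaling the extension class of the section to zero puts $C$ in a toric boundary.

Now undo the contractions one at a time. At each step the permitted centers form an irreducible family over the previous parameter space. On the member with a cycle, choose the center as follows.
\begin{itemize}
\item If the new curve is disjoint from the chain, take a smooth point of $\hat C$ outside $C$.
\item If it meets $C_j$ and is not in the chain, take a smooth point of $\hat C$ on $C_j$.
\item If it is an inner component of the chain, take the prescribed node of $C$.
\item If it is an end component, take the node of $\hat C$ at that end of $C$, or any node if $C$ is empty.
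\end{itemize}
In each case the new chain lies in an anticanonical cycle. By the proof of (a), the whole family lies in $\MM$.

The nodes of an anticanonical cycle can be smoothed independently in a deformation of the pair \cite[\S3]{Fr}. So we may assume that $\hat C=C+C_0$ with $C_0$ irreducible, and then prescribe the period point. These deformations stay in $\MM$, because $-K-C$ stays effective.

\emph{Effective classes.} Let $B$ be a divisor class with $\chi(B)>0$. On a rational surface exactly one of $B$ and $K-B$ is effective, and both conditions are closed in families. So effectivity of $B$ is constant on the component. Testing on $X$, where $H$ is nef and $K\cdot H<0$, gives
\begin{equation}\label{eq:effective}
B\text{ is effective}\iff H\cdot B\ge0
\end{equation}
on every member of the component.

(b) Specialize both pairs to cycles $C+C_0$ with the same injective period point. The isometry preserves the class $C_0\sim-K-C$ and the positive cone, which contains $H$. By \eqref{eq:effective} it preserves the effective classes with $e^2=K\cdot e=-1$. There are no $(-2)$-curves disjoint from the boundary. So the two specializations are isomorphic as marked pairs.

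(c) An open substack of an irreducible stack is connected. For the last assertion, take a member with cycle $C+C_0$ and injective period point. We have $H\cdot C_0>0$. Any irreducible curve $B$ outside the cycle has $K\cdot B<0$. So $\chi(B)=p_a(B)-K\cdot B>0$, and $H\cdot B\ge0$ by \eqref{eq:effective}.

If $H\cdot B=0$, then $B^2<0$, so $B$ is a $(-1)$-curve meeting the cycle once. Then $(K+\sum\delta_jC_j)\cdot B<0$. But the class of $B$ is effective on $X$ by \eqref{eq:effective}. This contradicts the nefness assumption.
\end{proof}

\section{Chains of Wahl singularities and exceptional bundles}\label{sec:Wahl}

We now define the two sides of the correspondence.

\begin{definition}
A \emph{stable collection} is a smooth polarized rational surface $(Y,H)$ with an exceptional collection $E_0,\dots,E_s$ of $H$-stable bundles satisfying \eqref{eq:window}. Two stable collections are \emph{equivalent} if they are related by deformation through stable collections and by tensoring all the $E_i$ with one line bundle.

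The \emph{type} of a stable collection consists of the lattice $\Pic Y$, the classes $K$ and $H$, the ranks of the $E_i$, and the classes $\mu(E_i)$ modulo simultaneous translation by $\Pic Y$. Types are considered up to isometry.
\end{definition}

\begin{definition}\label{def:chain}
Let $C$ be a chain on a smooth rational surface $X$, with $s\ge0$ distinguished components. They separate the other components into $s+1$ consecutive segments, numbered $0,\dots,s$. Suppose that the $i$th segment is either empty, in which case we put $n_i=a_i=1$, or has continued fraction $n_i^2/(n_ia_i-1)$ with $0<a_i<n_i$ coprime. Contract the nonempty segments to Wahl singularities $P_i$ on a surface $Z$. Let $\Gamma=\Gamma_1+\dots+\Gamma_s$ be the image of the distinguished components.

We call $(Z,\Gamma,H)$ a \emph{chain surface} if $H$ is a nef $\Q$-divisor class on $Z$ such that
\begin{enumerate}[label=\normalfont(\arabic*)]
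\item $H^2>0$ and $(K_Z+\Gamma)\cdot H<0$;
\item every irreducible curve $B$ with $H\cdot B=0$ is one of the $\Gamma_i$ and satisfies $K_Z\cdot B\ge0$.
\end{enumerate}
Two chain surfaces are \emph{equivalent} if the triples $(X,C,H)$ are related by deformation through triples of this kind.
\end{definition}

Contract the $H$-trivial curves of a chain surface. This gives a surface $W$ with cyclic quotient singularities on which $H$ is ample, and $Z\to W$ is an M-resolution. By \cite{KSB,BC}, choosing an M-resolution is the same as choosing a smoothing component at each singular point. This is the precise meaning of Theorem~\ref{thm:intro}(a).

For small $\varepsilon>0$ the class $H+\varepsilon K_Z$ is nef. Indeed, it is the sum of an ample class and an effective combination of the $H$-trivial curves, and it is nonnegative on those curves.

\begin{lemma}\label{lem:type}
Two stable collections are equivalent if and only if they have the same type.
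\end{lemma}

\begin{proof}
Equivalent collections clearly have the same type. Conversely, twist so that the isometry matches the classes $\mu(E_i)$. It then matches the Chern characters. By Proposition~\ref{prop:Torelli} with $C=0$, the two marked polarized surfaces belong to one irreducible family.

On any member, a stable sheaf with Chern character $\ch E_i$ has $\Ext^2=0$ and $\chi=1$, so it is exceptional. It is locally free, since otherwise its double dual would have $\chi>1$. It is unique, since there is a nonzero map between any two such bundles. It deforms with the surface and stays stable. So the locus where all $s+1$ bundles exist is open, hence connected, and it contains both surfaces.

On this locus, stability and \eqref{eq:window} give $\Hom(E_j,E_i)=\Ext^2(E_j,E_i)=0$ for $j>i$. Since $\chi(E_j,E_i)=0$, the bundles form an exceptional collection.
\end{proof}

Let $(Z,\Gamma,H)$ be a chain surface. The group $H^2(T_Z)$ is computed by the tangent sheaf of $X$ logarithmic along the exceptional curves \cite[\S2]{LP}. So it is a quotient of $H^2(T_X(-\log C))=0$. Hence $Z$ has a projective $\Q$-Gorenstein smoothing. The general fiber $Y$ has $q=0$ and an ample class of negative canonical degree, so it is rational.

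Let $\Lambda\subset\Pic X$ be the lattice spanned by the exceptional curves. Intersecting with them gives
\[
\gamma=(\gamma_i)\colon\Cl Z\to\Lambda^\vee/\Lambda=\bigoplus_iH_1(L_i;\Z)=\bigoplus_i\Z/n_i^2,
\]
where $L_i$ is the link of $P_i$. The kernel of $\gamma$ is $\Pic Z$. The Milnor fiber at $P_i$ has $H_1=\Z/n_i$ and $H_2=0$. As in \cite[\S\S3--4]{Cho}, specialization identifies
\begin{equation}\label{eq:PicY}
\Pic Y=\{D\in\Cl Z:\ n_i\mid\gamma_i(D)\text{ for all }i\},
\end{equation}
compatibly with intersection forms and canonical classes.

The map $\gamma$ is onto. Indeed, its cokernel is $H_1(Z^{\rm sm};\Z)$. Since $H_1(Y;\Z)=0$, Mayer--Vietoris gives a surjection
\[
\bigoplus\Z/n_i^2\to H_1(Z^{\rm sm};\Z)\oplus\bigoplus\Z/n_i.
\]
Comparing dimensions modulo each prime shows that $H_1(Z^{\rm sm};\Z)=0$. It follows that $\Lambda$ is primitive. So $\Cl Z$ is torsion-free and is the dual lattice of $\Pic Z$.

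Let $\alpha_i,\beta_i\in\Z/n_i^2$ be the classes of curve germs transversal to the first and last curves of the $i$th segment. They are generators, and $\alpha_i+\beta_i$ is divisible by $n_i$. Choose $D_0\in\Cl Z$ with $\gamma(D_0)=(\alpha_0,0,\dots,0)$. It is unique modulo $\Pic Z$. Put $D_i=D_0+\Gamma_1+\dots+\Gamma_i$. Then
\begin{equation}\label{eq:gamma}
\gamma(D_i)=(\alpha_0+\beta_0,\ \dots,\ \alpha_{i-1}+\beta_{i-1},\ \alpha_i,\ 0,\dots,0).
\end{equation}

We use Hacking's construction \cite{Ha} in the form given in \cite[Corollary~4.5]{Cho}. Suppose $D\in\Cl Z$ has $\gamma_i(D)=\alpha_i$ and $n_j\mid\gamma_j(D)$ for $j\ne i$. Then, after a base change, the general fiber carries an exceptional bundle of rank $n_i$ with $\mu=D$. For each relative polarization, this bundle is stable on the general fiber. When $n_i=1$ it is the line bundle given by \eqref{eq:PicY}. Let $E_i$ be the bundle attached to $D_i$.

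\begin{proposition}\label{prop:Hacking}
On a very general deformation of $Y$, the class $H$ is ample and $E_0,\dots,E_s$ is a stable collection. Its equivalence class $\mathsf E(Z)$ depends only on the equivalence class of $(Z,\Gamma,H)$.
\end{proposition}

\begin{proof}
Take $Y$ to be a very general fiber. Every polarization of $Z$ is then ample on $Y$, and each $E_i$ is stable for it. Passing to limits, $H$ and $H+\varepsilon K$ are nef on $Y$, and $E_i$ is semistable for both. These properties persist on a very general deformation of $Y$. On such a deformation $H$ is ample, by Proposition~\ref{prop:Torelli}(c) with $C=0$.

Suppose that $E=E_i$ has a subsheaf of smaller positive rank and the same $H$-slope. Its class $\mu$ differs from $\mu(E)$, since $E$ is stable for some polarization. So $E$ is unstable for generic classes $H'$ arbitrarily close to $H$. Let $F$ be the maximal $H'$-destabilizing subsheaf, $Q=E/F$, and $\xi=\mu(F)-\mu(Q)$. By Lemma~\ref{lem:Lipschitz}(a), $\xi\cdot H=0$ if $H'$ is close enough to $H$.

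By Lemma~\ref{lem:HN} and narrowness, $\Ext^*(F,Q)=0$ and $\Ext^2(Q,F)=0$. Since $E$ is simple, $\Hom(Q,F)=0$ and $\Ext^1(Q,F)\ne0$. So $\chi(Q,F)<0$, and \eqref{eq:skew} gives $K\cdot\xi>0$. Then $F$ destabilizes $E$ for $H+\varepsilon K$, a contradiction. Thus each $E_i$ is $H$-stable.

The inequalities \eqref{eq:window} say that $H\cdot\Gamma_i\ge0$ and $(K+\Gamma)\cdot H<0$. For $i<j$ put $\xi=\Gamma_{i+1}+\dots+\Gamma_j$. Adjunction on $Z$ gives
\[
\xi\cdot(\xi+K)=-2+(1-n_i^{-2})+(1-n_j^{-2}).
\]
So $\chi(E_j,E_i)=0$ by \eqref{eq:pair}. The collection is then exceptional, as in Lemma~\ref{lem:type}. By \eqref{eq:PicY}, its type is determined by $\Pic X$ together with the classes $K$, $H$, $C_j$. The last assertion follows from Lemma~\ref{lem:type}.
\end{proof}

\section{Degenerations from exceptional collections}\label{sec:main}

\begin{theorem}\label{thm:main}
The map $Z\mapsto\mathsf E(Z)$ is a bijection from equivalence classes of chain surfaces to equivalence classes of stable collections.
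\end{theorem}

\subsection{Uniqueness of the degeneration}
Suppose $\mathsf E(Z)=\mathsf E(Z')$. Then $n_i=n_i'$, and there is an isometry $g\colon\Pic Y\to\Pic Y'$ preserving $K$ and $H$ such that
\[
g(D_i)=D_i'+\ell\quad\text{for all }i,\qquad\ell\in\Pic Y'.
\]
We lift $g$ to the resolutions.

\emph{The singularities agree.} The log discrepancies of the first and last curves of the $i$th segment are $a_i/n_i$ and $1-a_i/n_i$. So \eqref{eq:gamma} gives
\begin{equation}\label{eq:degree}
K\cdot D_i\equiv-a_i/n_i\pmod\Z .
\end{equation}
Hence $a_i=a_i'$. We may therefore identify $\Lambda$ with $\Lambda'$, curve by curve.

Pushforward to $Z$ and intersection with the exceptional curves identify
\begin{equation}\label{eq:glue}
\Pic X=\{(D,u)\in\Cl Z\oplus\Lambda^\vee:\ \gamma(D)=u\bmod\Lambda\}.
\end{equation}
The intersection form is the orthogonal sum of the rational forms on the two summands.

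\emph{The class $\ell$ is Cartier.} Put $q(D)=\frac12D\cdot(D-K)$. The corresponding function on $\Pic X$ takes integer values. So by \eqref{eq:glue}, $q(D)\bmod\Z$ depends only on $\gamma(D)$ and the continued fractions. By \eqref{eq:gamma}, $q(D_i)\equiv q(D_i')$ modulo $\Z$. On the other hand,
\[
q(D_i)=q(D_i'+\ell)=q(D_i')+q(\ell)+\ell\cdot D_i',
\]
and $q(\ell)\in\Z$ because $\ell\in\Pic Y'$. So $\ell\cdot D_i'\in\Z$ for all $i$. By \eqref{eq:PicY} and \eqref{eq:gamma}, $\Cl Z'$ is generated by $\Pic Y'$ and the $D_i'$. Hence $\ell$ lies in the dual lattice $\Pic Z'$. Replacing $D_0'$ by $D_0'+\ell$, we may assume $g(D_i)=D_i'$.

\emph{The lift.} Now $g$ maps $\Cl Z$ onto $\Cl Z'$, and by duality it maps $\Pic Z$ onto $\Pic Z'$. By \eqref{eq:gamma} the $D_i$ generate $\Cl Z/\Pic Z$, so $\gamma'\circ g=\gamma$. By \eqref{eq:glue}, $g\oplus\mathrm{id}$ is an isometry $\Pic X\to\Pic X'$. It preserves $K$, $H$ and the exceptional curves. It also preserves the distinguished components, because $\Gamma_i=D_i-D_{i-1}$. By Proposition~\ref{prop:Torelli}(b) and (c), the two chain surfaces are equivalent. This proves injectivity.

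\subsection{Existence of the degeneration}\label{subsec:existence}
We need Perling's main theorem.

\begin{theorem}[Perling \cite{Pe}]\label{thm:Perling}
Let $F_1,\dots,F_N$ be objects of positive ranks $r_j$ on a smooth rational surface $Y$, where $N=\rk K_0(Y)$. Assume $\chi(F_j,F_j)=1$ and $\chi(F_k,F_j)=0$ for $k>j$. Put
\[
A_j=\mu(F_{j+1})-\mu(F_j)\quad(j<N),\qquad A_N=A_0=\mu(F_1)-\mu(F_N)-K .
\]
There are a complete toric surface $Z_0$ and an isometry $\varphi\colon\Pic(Y)_\Q\to\Cl(Z_0)_\Q$ which preserves $K$ and sends $A_1,\dots,A_N$ to the boundary curves in cyclic order. The fixed point $Q_j$ between $A_{j-1}$ and $A_j$ is a Wahl singularity of index $r_j$, or a smooth point if $r_j=1$.
\end{theorem}

Let $E_0,\dots,E_s$ be a stable collection on $(Y,H)$.

\emph{Step 1: a full collection.} Order classes $\mu$ lexicographically by the pair $(H\cdot\mu,\,K\cdot\mu)$. Suppose $i<j$ and $E_i,E_j$ have the same $H$-slope. Then only $\Ext^1(E_i,E_j)$ can be nonzero. By \eqref{eq:skew}, $K\cdot\mu(E_i)\le K\cdot\mu(E_j)$, with equality only if the two bundles are orthogonal. So the collection is nondecreasing in this order, and tied members are orthogonal.

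Lemma~\ref{lem:Bongartz}(b) gives a rigid iterated extension $T$ of the $E_i$ in which each $E_i$ occurs. It is $H$-narrow by \eqref{eq:window}. By Proposition~\ref{prop:complete} it is a summand of an $H$-narrow tilting bundle $U$.

For generic $H'$ in a small neighborhood of $H$, the bundle $U$ is narrow and the $E_i$ are stable. The classes $\mu$ of the $H'$-factors of $U$ lie in a finite set, by Lemma~\ref{lem:Lipschitz}(a). Add the $\mu(E_i)$ to this set. Choose $\varepsilon>0$ small, and then choose $H'$ very close to $H+\varepsilon K$. On the finite set, the order by $H'$-slope then refines the lexicographic order. Sorting the $E_i$ by $H'$-slope only permutes orthogonal members. So the $E_i$ are the $H'$-factors of $T$.

The $H'$-factors $F_1,\dots,F_N$ of $U$ therefore form a full exceptional collection containing all the $E_i$. By \eqref{eq:skew}, lexicographically tied members have Euler pairing zero in both directions. Permuting them preserves the hypotheses of Theorem~\ref{thm:Perling}. So we may assume $E_i=F_{j_i}$ with $j_0<\dots<j_s$. By construction and the narrowness of $U$,
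\begin{equation}\label{eq:nef}
H\cdot A_j\ge0,\qquad H\cdot A_N>0,\qquad K\cdot A_j\ge0\ \text{ whenever }H\cdot A_j=0 .
\end{equation}

\emph{Step 2: the toric surface.} Let $Z_0$ be given by Theorem~\ref{thm:Perling}, and transport $H$ to it by $\varphi$. By \eqref{eq:nef}, $H$ is nef. An $H$-trivial curve has negative square, so it is a boundary curve. Thus $(Z_0,A_1+\dots+A_{N-1},H)$ is a chain surface.

Let $F_1',\dots,F_N'$ on $Y'$ represent $\mathsf E(Z_0)$. These bundles have ranks $r_j$, and $\mu(F_j')=\varphi(\mu(F_j))+\nu$ for a fixed $\nu\in\Pic(Y')_\Q$. Extend $\varphi$ by the identity on $H^0$ and $H^4$, and put $\Phi(x)=e^\nu\varphi(x)$. The discriminant of an exceptional bundle depends only on its rank. Hence $\Phi(\ch F_j)=\ch F_j'$.

Both sequences have length $N$ and unitriangular Euler matrices, so they are $\Z$-bases of $K_0(Y)$ and $K_0(Y')$. Thus $\Phi$ identifies these groups. Applying it to $\OO_Y$ shows that $\nu\in\Pic Y'$. Applying it to classes of rank zero shows that $\varphi(\Pic Y)=\Pic Y'$. Consequently the subcollection $F'_{j_0},\dots,F'_{j_s}$ has the same type as $E_0,\dots,E_s$.

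\emph{Step 3: removing the extra points.} Near a fixed point, $Z_0$ is $(xy=z^n)\subset\C^3/\frac1n(1,-1,a)$, and its toric boundary $\partial$ is $(z=0)$. The deformation $xy=z^n+t$ smooths both the surface and the boundary. The obstructions to globalizing local deformations of the pair lie in
\[
H^2(T_{Z_0}(-\log\partial))=H^2(\OO_{Z_0}^{\oplus2})=0 .
\]
So there is a $\Q$-Gorenstein deformation of the pair which is trivial at $Q_{j_0},\dots,Q_{j_s}$ and is this smoothing at all other fixed points.

Let $Z_1$ be a general fiber. The boundary arc from $Q_{j_{i-1}}$ to $Q_{j_i}$ deforms to a smooth rational curve $\Gamma_i$ on $Z_1$. The minimal resolution $X_1$ thus carries a chain $C$ as in Definition~\ref{def:chain}, and $(K+\Gamma)\cdot H\le-A_N\cdot H<0$.

For small rational $\varepsilon>0$, the classes $H$ and $H+\varepsilon K$ are nef on the toric surface $Z_0$. Suitable multiples are globally generated line bundles without higher cohomology. So both classes remain nef on $Z_1$. In particular, $K\cdot\Gamma_i\ge0$ whenever $H\cdot\Gamma_i=0$. The pullback of $K_{Z_1}$ is $K_{X_1}+\sum\delta_jC_j$ with $0\le\delta_j<1$. By Proposition~\ref{prop:Torelli}(c), $H$ is ample off $C$ on a general deformation of $(X_1,C)$. This deformation defines a chain surface $Z$.

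It remains to compute the type of $\mathsf E(Z)$. As in \eqref{eq:PicY}, specialization identifies $\Cl Z$ with the group of classes on $Z_0$ whose local class at each smoothed point is divisible by its index. It preserves the local classes at the other points. So the lattice \eqref{eq:PicY} for $Z$ is $\Pic Y'$.

By \eqref{eq:gamma}, the class $\mu(F'_{j_0})$ lies in $\Cl Z$ and has local classes $(\alpha_0,0,\dots,0)$. We may take it as $D_0$. Then $D_i=\mu(F'_{j_i})$ for all $i$. By Step~2 and Lemma~\ref{lem:type}, $\mathsf E(Z)$ is the class of $E_0,\dots,E_s$. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Applications and an example}
An \emph{orientation} of a cyclic quotient singularity is a numbering of its resolution chain from one end.

\begin{corollary}\label{cor:one}
Stable collections of constant $H$-slope, other than single line bundles, correspond bijectively to polarized rational surfaces $(W,H)$ with $K_W\cdot H<0$ and exactly one singular point, which is an oriented cyclic quotient singularity with a chosen smoothing component. Both sides are taken up to equivalence.

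Under this bijection, orthogonal collections of $d$ bundles correspond to the singularities $\frac1{dn^2}(1,dna-1)$ with their $\Q$-Gorenstein component, where $n=1$ means $A_{d-1}$. All $d$ bundles have rank $n$ and satisfy $K\cdot c_1\equiv-a\pmod n$.
\end{corollary}

\begin{proof}
The slope is constant exactly when $H\cdot\Gamma_i=0$ for all $i$, that is, when the whole chain contracts to one point of $W$. By \eqref{eq:skew} and stability, the collection is then orthogonal exactly when $K\cdot\Gamma_i=0$ for all $i$. This says that the M-resolution is crepant. Crepant M-resolutions are those of the $\Q$-Gorenstein components of the singularities $\frac1{dn^2}(1,dna-1)$, and they have $d$ points of type $\frac1{n^2}(1,na-1)$ \cite{KSB,BC}. The congruence is \eqref{eq:degree}.
\end{proof}

In the orthogonal case, the divisors $D_i$ are those of \cite[\S5]{Cho}, so the bundles are Cho's. If $Y$ is rational with $K_Y^2\ge0$, then $-K_Y$ is effective. For such surfaces the corollary covers all polarizations.

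\begin{corollary}\label{cor:toric}
Every full stable collection is equivalent to the collection of a toric chain surface. The maximal runs of equal slope correspond to the torus fixed points of the polarized toric surface $W$. A run which is an orthogonal block of $d$ bundles of rank $n$ gives a point of type $\frac1{dn^2}(1,dna-1)$.
\end{corollary}

\begin{proof}
In \S\ref{subsec:existence} the $F_j$ are the given bundles, so Step~2 shows that $Z_0$ itself has the required collection. Contract its $H$-trivial curves and argue as in Corollary~\ref{cor:one} at each fixed point.
\end{proof}

For example, let $W$ be the cone over the rational normal quartic, with hyperplane class $H$. Its vertex $\frac14(1,1)$ has two smoothing components. For the $\Q$-Gorenstein component, $Z=W$ and $s=0$. The collection is the tangent bundle of $\PP^2$, polarized by $\OO(2)$. For the Artin component, $Z=\FF_4$, $s=1$, and $\Gamma_1$ is the negative section. The collection is $\OO,\OO(1,-2)$ on $\PP^1\times\PP^1$, polarized by $\OO(1,2)$. The two line bundles have equal slope and a two-dimensional $\Ext^1$, in agreement with $K\cdot\Gamma_1=2$.

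\begin{remark}\label{rem:enriques}
The correspondence does not extend to all surfaces with $p_g=q=0$ and $K\cdot H\le0$. Enriques surfaces carry stable exceptional bundles of odd rank $n>1$ \cite{Zu}. These have $K\cdot c_1=0$. The bundle attached to a Wahl singularity of index $n$ has $K\cdot c_1$ prime to $n$, by the computation \eqref{eq:degree}.
\end{remark}

\begin{thebibliography}{GHK}
\bibitem[BC]{BC} K.~Behnke and J.~A.~Christophersen, \emph{M-resolutions and deformations of quotient singularities}, Amer. J. Math. \textbf{116} (1994).
\bibitem[Bo]{Bo} K.~Bongartz, \emph{Tilted algebras}, Representations of algebras, Lecture Notes in Math. \textbf{903}, Springer, 1981.
\bibitem[Cho]{Cho} Y.~Cho, \emph{Orthogonal exceptional collections from $\Q$-Gorenstein degeneration of surfaces}, arXiv:2005.09884.
\bibitem[Fr]{Fr} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.
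\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. \textbf{151} (2015); arXiv:1211.6367.
\bibitem[Ha]{Ha} P.~Hacking, \emph{Exceptional bundles associated to degenerations of surfaces}, Duke Math. J. \textbf{162} (2013).
\bibitem[HP]{HP} P.~Hacking and Y.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. \textbf{146} (2010).
\bibitem[HiP]{HiP} L.~Hille and M.~Perling, \emph{Tilting bundles on rational surfaces and quasi-hereditary algebras}, Ann. Inst. Fourier \textbf{64} (2014).
\bibitem[Kar]{Kar} B.~V.~Karpov, \emph{On the structure of semistable rigid sheaves on algebraic surfaces}, arXiv:alg-geom/9511017.
\bibitem[KN]{KN} B.~V.~Karpov and D.~Yu.~Nogin, \emph{Three-block exceptional collections over del Pezzo surfaces}, Izv. Math. \textbf{62} (1998).
\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{Semi-orthogonal decomposition and smoothing}, arXiv:2112.14452.
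\bibitem[KSB]{KSB} J.~Koll\'ar and N.~I.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988).
\bibitem[Ku]{Ku} S.~A.~Kuleshov, \emph{Exceptional and rigid sheaves on surfaces with anticanonical class without base components}, arXiv:alg-geom/9511016.
\bibitem[KO]{KO} S.~A.~Kuleshov and D.~O.~Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. \textbf{44} (1995).
\bibitem[LP]{LP} Y.~Lee and J.~Park, \emph{A simply connected surface of general type with $p_g=0$ and $K^2=2$}, Invent. Math. \textbf{170} (2007).
\bibitem[MM]{MM} N.~Mohan Kumar and M.~P.~Murthy, \emph{Curves with negative self-intersection on rational surfaces}, J. Math. Kyoto Univ. \textbf{22} (1982/83).
\bibitem[Pe]{Pe} M.~Perling, \emph{Combinatorial aspects of exceptional sequences on (rational) surfaces}, Math. Z. \textbf{288} (2018); arXiv:1311.7349.
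\bibitem[TU]{TU} J.~Tevelev and G.~Urz\'ua, \emph{Categorical aspects of the Koll\'ar--Shepherd-Barron correspondence}, arXiv:2204.13225.
\bibitem[UZ]{UZ} G.~Urz\'ua and J.~P.~Z\'u\~niga, \emph{Wahl singularities in degenerations of del Pezzo surfaces}, arXiv:2504.19929.
\bibitem[Zu]{Zu} S.~Zube, \emph{Exceptional vector bundle on Enriques surfaces}, arXiv:alg-geom/9410026.
\end{thebibliography}
\end{document}
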